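# Light ladders and clasp conjectures in all types

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every simple Lie algebra we give a product formula for the determinant of the local intersection form of an arbitrary tensor product at an arbitrary summand. This proves the all-type clasp conjecture of Bodish and Wu, which generalizes that of Elias, and Kuperberg's conjecture that trihedron determinants are $q$-round. We also extend Elias's double ladder theorem to all types, and obtain a finite integral presentation of the category of fundamental representations.

## 1. Introduction

Let $\mathfrak g$ be a complex simple Lie algebra with roots $\Phi$, weight lattice $P$, Weyl group $W$ and fundamental weights $\varpi_a$. Short roots have $|\alpha|^2=2$. Put
$$q_\alpha=q^{|\alpha|^2/2},\qquad [n]_\alpha=\frac{q_\alpha^n-q_\alpha^{-n}}{q_\alpha-q_\alpha^{-1}},\qquad h_\alpha(\gamma)=(\gamma+\rho,\alpha^\vee).$$
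Let $V(\lambda)$ be the simple $U_q(\mathfrak g)$-module of highest weight $\lambda$. Let $\mathbf{Fund}$ be the category of tensor products of the $V(\varpi_a)$.

### Previous results

For $\mathfrak{sl}_n$, Elias [E] proved that double ladders are a basis of the web category of [CKM], and that webs present $\mathbf{Fund}$ over $\mathbb Z[q^{\pm1}]$. He also conjectured a formula for the local intersection forms of $V(\lambda)\otimes V(\varpi_a)$, which are the coefficients in the recursion for clasps. He proved it for $n\le4$.

*Intersection forms.* Martin and Spencer [MS] proved Elias's conjecture for all $n$. Bodish [B2] treated $C_2$, and Bodish and Wu [BW] treated $G_2$. The paper [BW] records two general conjectures:

* the clasp conjecture for extremal weights of fundamental representations in any type [BW, §1.2];
* Kuperberg's conjecture that the determinant of the trihedron pairing in dual canonical bases is *$q$-round*, that is, a quotient of products of quantum integers [BW, §1.3]. It was known for $\mathfrak{sl}_2$, with partial evidence in rank two.

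There are related results in general type. Jantzen computed such determinants when one factor is a Verma module [J2]. Mudrov expressed the form through the extremal projector [Mu]. The tilting sum formula [AK] gives orders of vanishing of the determinant in the tilting case.

*Presentations and bases.* Presentations of $\mathbf{Fund}$ are known in rank two [Ku], in type $A$ [CKM, E], and over $\mathbb C(q)$ in types $C$ [BERT] and $B$ [BER]. Integral double ladders in type $C_2$ are in [B1]. The crystal ($q=0$) analogue has a presentation in all types [AHT]. I know of no finite presentation of $\mathbf{Fund}$ in types $D$, $E$ or $F$.

### New results

For dominant weights $\boldsymbol\lambda=(\lambda_1,\dots,\lambda_k)$ put $V(\boldsymbol\lambda)=\bigotimes_j V(\lambda_j)$. The *local intersection form* on $\operatorname{Hom}(V(\boldsymbol\lambda),V(\nu))$ is defined by
$$f\circ\mathbb D(g)=\kappa(f,g)\,\mathrm{id}.$$
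Here $\mathbb D$ is the duality defined in §2, which plays the role of turning a web upside down. Let $\kappa(\boldsymbol\lambda;\nu)$ be the matrix of this form in the dual canonical basis.

For $k=2$ that basis consists of the clasped elementary light ladders $L_{\lambda,b}$ of §2. Elias's triple and quintuple clasp expansions then read
$$\mathrm{id}_{V(\lambda)\otimes V(\mu)}=\sum_\nu\sum_{b,b'}\big(\kappa(\lambda,\mu;\nu)^{-1}\big)_{bb'}\,\mathbb D(L_{\lambda,b})\,L_{\lambda,b'}.$$

For any $\gamma\in P$ put $A_\gamma=\sum_w\operatorname{sgn}(w)e^{w\gamma}$ and $\chi(\gamma)=A_{\gamma+\rho}/A_\rho$. Let $\langle\ ,\ \rangle$ be the pairing on $\mathbb Z[P]^W$ for which the irreducible characters are orthonormal. Extend tensor product multiplicities to all weights by
$$c(\gamma_1,\dots,\gamma_k;\gamma)=\langle\chi(\gamma_1)\cdots\chi(\gamma_k),\chi(\gamma)\rangle .$$

**Theorem A.** For every $\mathfrak g$ and all dominant $\lambda_1,\dots,\lambda_k,\nu$,
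$$\det\kappa(\boldsymbol\lambda;\nu)=\prod_{\alpha>0}\left(\ \prod_{n\ge1}\left(\frac{[h_\alpha(\nu)+n]_\alpha}{[n]_\alpha}\right)^{c(\boldsymbol\lambda;\,\nu+n\alpha)}\ \prod_{j=1}^k\ \prod_{0<n<h_\alpha(\lambda_j)}[n]_\alpha^{\,c(\lambda_1,\dots,\lambda_j-n\alpha,\dots,\lambda_k;\,\nu)}\right).$$

The product is finite. No genericity or multiplicity-one hypothesis is needed.

For example, take $\mathfrak{sl}_3$ with $\lambda_1=\lambda_2=\nu=\rho$. The multiplicity is $2$ and the formula gives $[5]$. At $q=1$ the two basis maps send $X\otimes Y$, up to sign, to the traceless parts of $XY$ and $YX$. Their Gram determinant is $(7/3)^2-(2/3)^2=5$.

**Theorem B (the clasp conjecture in all types).** Let $\mu$ be any dominant weight and $\xi\in W\mu$. Suppose $\lambda$ and $\lambda+\xi$ are dominant. Then $V(\lambda+\xi)$ occurs once in $V(\lambda)\otimes V(\mu)$, and
$$\kappa(\lambda,\mu;\lambda+\xi)=\prod_{\alpha>0,\ (\xi,\alpha)<0}\frac{[h_\alpha(\lambda)]_\alpha}{[h_\alpha(\lambda+\xi)]_\alpha}.$$

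The conjecture of [BW] is the case of fundamental $\mu$. In general type it leaves the normalizations of the duality and the ladders unspecified. We fix them in §2.

**Corollary C (Kuperberg's conjecture).** For every $\mathfrak g$ and all dominant $\lambda_1,\lambda_2,\lambda_3$, the trihedron determinant is $q$-round. More precisely, it is the product in Theorem A with $k=3$ and $\nu=0$, up to a unit $\pm q^s$ depending on the identifications $V(\lambda)^*\cong V(-w_0\lambda)$.

Choose $r$ with $r(P,P)\subset\mathbb Z$. Let $\Pi$ be the product of the Gram determinants of the fundamental Weyl modules, which Proposition 6 makes explicit. Put $\Bbbk_0=\mathbb Z[q^{\pm1/r},\Pi^{-1}]$.

**Theorem D.** Let $\mathfrak g$ be arbitrary and let $\Bbbk$ be any commutative $\Bbbk_0$-algebra.

1. There are elementary light ladders $Y_b$, indexed by the non-highest elements of the fundamental crystals, whose double ladders form a basis of every morphism space of $\mathbf{Fund}_\Bbbk$.
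2. As a $\Bbbk$-linear braided monoidal category, $\mathbf{Fund}_\Bbbk$ is presented by the $Y_b$, their duals, and the finite list of relations in §7. Each relation expands a diagram with at most two vertices in double ladders.

Two limitations should be stated. In higher multiplicity, Theorem A gives the determinant and not the individual entries. In Theorem D the coefficients of the relations come from finite linear algebra rather than a closed formula, and the list is far from minimal. So Theorem D does not replace the compact presentations known in types $A$, $B$, $C$ and $G_2$.

*Credit for methods.* Comparing Gram determinants inside a tensor product is Jantzen's idea [J1, J2]. Proposition 6 is the Jantzen sum formula [J1, AK]. We need it as an exact identity of rational functions, so we include a short proof. Section 6 follows ideas of [E] and [AST], and Section 7 follows the outline of Elias's spanning argument.

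## 2. Conventions and quoted facts

Put $\mathcal A=\mathbb Z[q^{\pm1}]$ and $q_i=q_{\alpha_i}$. We use Kashiwara's coproduct [Ka]:
$$E_i\mapsto E_i\otimes K_i^{-1}+1\otimes E_i,\qquad F_i\mapsto F_i\otimes1+K_i\otimes F_i .$$
This is the coproduct of [Lu] with $v=q^{-1}$ and the factors reversed.

A symmetric form is *contravariant* if distinct weight spaces are orthogonal and $(F_iu,u')=(u,q_i^{-1}K_iE_iu')$. It then satisfies $(E_iu,u')=(u,q_i^{-1}K_i^{-1}F_iu')$. The module $V(\lambda)$ has a unique contravariant form with $(v_\lambda,v_\lambda)=1$. The product form on $V(\boldsymbol\lambda)$ is contravariant.

Write $\operatorname{wt}\boldsymbol\lambda=\sum\lambda_j$. For a morphism $f:V(\boldsymbol\lambda)\to V(\boldsymbol\mu)$ with adjoint $f^\dagger$, set
$$\mathbb D(f)=q^{-(\operatorname{wt}\boldsymbol\lambda-\operatorname{wt}\boldsymbol\mu,\ \rho)}f^\dagger .$$
This is a monoidal anti-involution.

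Let $\Delta(\lambda)$ be the $\mathcal A$-lattice generated from $v_\lambda$ by divided powers. Let $\nabla(\lambda)$ be its dual lattice, and put $\Delta(\boldsymbol\lambda)=\bigotimes\Delta(\lambda_j)$. For a crystal element $b$ put $\varepsilon(b)=\sum_i\varepsilon_i(b)\varpi_i$ and $\varphi(b)=\varepsilon(b)+\operatorname{wt}b$. We quote four facts.

**(F1)** [Lu, 19.3, 27.3] The lattice $\Delta(\boldsymbol\lambda)$ has a canonical basis $B(\boldsymbol\lambda)$ of weight vectors. It is unitriangular with respect to the pure tensors of canonical basis vectors, and $(b,b')\in\delta_{bb'}+q\mathbb Z[q]$. The basis $B(\lambda)$ is fixed by the bar involution of $V(\lambda)$.

**(F2)** [Lu, 27.1–27.3] List the distinct highest weights $\nu_1,\nu_2,\dots$ of $V(\boldsymbol\lambda)$ so that $\nu_i>\nu_j$ implies $i<j$. Let $M^j$ be the intersection of $\Delta(\boldsymbol\lambda)$ with the sum of the first $j$ isotypic components. Then $M^j$ is spanned by part of $B(\boldsymbol\lambda)$. With its induced basis, $M^j/M^{j-1}$ is a direct sum of copies of $(\Delta(\nu_j),B(\nu_j))$.

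Call the basis elements giving the top vectors of these copies *highest*. Write $B(\boldsymbol\lambda)^\nu$ for the highest elements of weight $\nu$.

**(F3)** ([Lu, 27.3.2] and the tensor product rule [Ka].) Let $v$ be the tensor product of the $v_{\lambda_j}$, and let $b\in B(\mu)$. Then $v\otimes b\in B(\boldsymbol\lambda,\mu)$. It is highest if and only if $\operatorname{wt}\boldsymbol\lambda-\varepsilon(b)$ is dominant. For $k=1$ there are no other highest elements.

**(F4)** [DK, §1.9] Fix $\gamma\ge0$ in the root lattice, and let $\mathrm{Par}$ be Kostant's partition function. If all $(\lambda,\alpha_i^\vee)$ are large, the Gram determinant of $\Delta(\lambda)_{\lambda-\gamma}$ is, up to a unit of $\mathcal A$,
$$\prod_{\alpha>0}\prod_{n\ge1}\big([h_\alpha(\lambda)-n]_\alpha/[n]_\alpha\big)^{\mathrm{Par}(\gamma-n\alpha)}.$$
This is the quantum Shapovalov determinant written in the divided-power PBW basis. For large $\lambda$ the weight space is that of the Verma module.

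**Lemma 1.** For $\nu\in P$, the module
$$C_\nu(\boldsymbol\lambda)=\Delta(\boldsymbol\lambda)_\nu\Big/\sum_{i,\ n\ge1}F_i^{(n)}\Delta(\boldsymbol\lambda)_{\nu+n\alpha_i}$$
is free with basis $B(\boldsymbol\lambda)^\nu$. For dominant $\nu$, the map $f\mapsto(v_\nu,f(\cdot))$ identifies $\operatorname{Hom}(\Delta(\boldsymbol\lambda),\nabla(\nu))$ with the dual of $C_\nu(\boldsymbol\lambda)$.

*Proof.* By (F2), the non-highest basis elements of weight $\nu$ span the part of $\Delta(\boldsymbol\lambda)_\nu$ lying in components of highest weight $>\nu$. This part contains the images of the $F_i^{(n)}$. Conversely, such a basis element in $M^j\setminus M^{j-1}$ lies in the sum of those images modulo $M^{j-1}$. Induction on $j$ gives the first claim.

The stated map is bijective over $\mathbb Q(q)$ by complete reducibility. The lattice $\Delta(\nu)$ is generated by $v_\nu$, and adjoints of divided powers preserve $\Delta(\boldsymbol\lambda)$. So $f(\Delta(\boldsymbol\lambda))\subset\nabla(\nu)$ exactly when the functional is integral. ∎

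The *dual canonical basis* $\{f_b\}$ of the morphism space is the basis dual to $B(\boldsymbol\lambda)^\nu$. Let $\{b^*\}$ be the basis of $V(\boldsymbol\lambda)$ dual to $B(\boldsymbol\lambda)$. Then $f_b^\dagger(v_\nu)=b^*$, so
$$\kappa(f_b,f_{b'})=q^{-(\operatorname{wt}\boldsymbol\lambda-\nu,\ \rho)}\,(b^*,b'^*).\tag{1}$$

For $b\in B(\mu)$ with $\lambda-\varepsilon(b)$ dominant, put $L_{\lambda,b}=f_{v_\lambda\otimes b}$. By (F3) it is the unique morphism $V(\lambda)\otimes V(\mu)\to V(\lambda+\operatorname{wt}b)$ such that
$$L_{\lambda,b}(v_\lambda\otimes b')=\delta_{bb'}\,v_{\lambda+\operatorname{wt}b}\qquad\text{whenever }\operatorname{wt}b'=\operatorname{wt}b.\tag{2}$$
By (2), it equals the composite
$$V(\lambda)\otimes V(\mu)\to V(\lambda-\varepsilon(b))\otimes V(\varepsilon(b))\otimes V(\mu)\xrightarrow{1\otimes L_{\varepsilon(b),b}}V(\lambda-\varepsilon(b))\otimes V(\varphi(b))\to V(\lambda+\operatorname{wt}b),$$
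where the outer maps are the inclusion and projection of top summands. So $L_{\lambda,b}$ is built from clasps and one fixed map at the smallest possible $\lambda$. This is the property that [BW, §1.2] requires of an elementary light ladder.

## 3. Gram determinants in a tensor product

Let $\Gamma$ be the multiplicative group of rational functions with value $1$ at $q=0$. **We write $\Gamma$ additively.** It contains $\{n\}_\alpha=q_\alpha^{n-1}[n]_\alpha$ for $n\ge1$. By (F1), it also contains:

* the Gram determinant $g_\eta(\lambda)$ of the weight $\eta$ part of $B(\lambda)$;
* the Gram determinant $d(\boldsymbol\lambda;\nu)$ of $\{b^*:b\in B(\boldsymbol\lambda)^\nu\}$.

Put $J(\lambda)=\sum_\eta g_\eta(\lambda)e^\eta\in\Gamma\otimes\mathbb Z[P]$.

**Lemma 2.** $J(\lambda)$ is $W$-invariant.

*Proof.* Lusztig's symmetry $T_i$ maps $\Delta(\lambda)_\eta$ onto $\Delta(\lambda)_{s_i\eta}$. On an $i$-string of dimension $m+1$ with top vector $u$, it sends $F_i^{(j)}u$ to a signed power of $q$ times $F_i^{(m-j)}u$ [Lu, 5.2]. The vectors $F_i^{(j)}u$ and $F_i^{(m-j)}u$ have the same norm, and $V(\lambda)$ is an orthogonal sum of $i$-strings. So $g_\eta$ and $g_{s_i\eta}$ differ by a power of $q$. Both lie in $\Gamma$, so they are equal. ∎

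Hence $J(\lambda)=\sum_{\nu<\lambda}J_{\lambda\nu}\chi(\nu)$, summed over dominant $\nu$. Extend $\chi(\lambda)\mapsto J(\lambda)$ to an additive map $J$ on $\mathbb Z[P]^W$. The determinants $d$ measure the failure of $J$ to be a derivation.

**Proposition 3.**
$$\sum_\nu d(\boldsymbol\lambda;\nu)\chi(\nu)=J\Big(\prod_j\chi(\lambda_j)\Big)-\sum_jJ(\lambda_j)\prod_{l\ne j}\chi(\lambda_l).$$

*Proof.* Compute the generating function of the Gram determinants of the weight spaces of $\Delta(\boldsymbol\lambda)$ in two ways. In the basis of pure tensors it is $\sum_jJ(\lambda_j)\prod_{l\neq j}\chi(\lambda_l)$, by the formula for the determinant of a Kronecker product.

Now pass to $B(\boldsymbol\lambda)$. Then replace each basis element $b\in M^j\setminus M^{j-1}$ by its projection $\pi(b)$ to the $j$-th isotypic component. Both changes of basis are unitriangular, and distinct isotypic components are orthogonal.

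The component of type $\nu$ is the tensor product of $V(\nu)$ with the space of singular vectors of weight $\nu$, and it carries the product form. By (F2), its new basis is $B(\nu)\otimes\{\pi(b):b\in B(\boldsymbol\lambda)^\nu\}$. These $\pi(b)$ are dual to the singular vectors $b^*$, so their Gram determinant is $-d(\boldsymbol\lambda;\nu)$. The generating function is therefore also
$$\sum_\nu\big(c(\boldsymbol\lambda;\nu)J(\nu)-d(\boldsymbol\lambda;\nu)\chi(\nu)\big).\qquad∎$$

Write $\lambda^*=-w_0\lambda$ and $(e^\eta)^*=e^{-\eta}$.

**Lemma 4.** $d(\lambda,\nu^*;0)=\delta_{\lambda\nu}\sum_{\alpha>0}\big(\{h_\alpha(\lambda)\}_\alpha-\{h_\alpha(0)\}_\alpha\big)$.

*Proof.* For $\lambda\ne\nu$ the determinant is empty. Otherwise let $s\in V(\lambda)\otimes V(\lambda^*)$ be the dual canonical invariant. Define $\phi:V(\lambda)\to V(\lambda^*)$ by $\phi(u)=((u,\cdot)\otimes1)(s)$. It negates weights, and invariance of $s$ gives
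$$E_i\phi=-q_i^{-1}\phi F_i,\qquad F_i\phi=-q_i\phi E_i .$$
These relations give $(\phi F_iu,\phi u')=q_i^2\,(\phi u,\phi(q_i^{-1}K_iE_iu'))$. Hence the form defined on $V(\lambda)_\eta$ by $q^{-2(\lambda-\eta,\rho)}(\phi u,\phi u')$ is contravariant.

By (F3), $\phi(v_\lambda)$ is dual to the lowest canonical basis vector. So it has norm $1$ by Lemma 2. Therefore $(\phi u,\phi u')=q^{2(\lambda-\eta,\rho)}(u,u')$. Summing over an orthogonal basis of weight vectors,
$$(s,s)=\sum_\eta\dim V(\lambda)_\eta\,q^{2(\lambda-\eta,\rho)}.$$
The quantum Weyl dimension formula finishes the proof. ∎

Take the coefficient of the trivial character in Proposition 3 for $(\lambda,\nu^*)$. This gives
$$\big\langle J(\chi(\lambda)\chi(\nu)^*),1\big\rangle=J_{\lambda\nu}+J_{\nu^*\lambda^*}+\delta_{\lambda\nu}\sum_{\alpha>0}\big(\{h_\alpha(\lambda)\}_\alpha-\{h_\alpha(0)\}_\alpha\big).\tag{3}$$

## 4. The sum formula

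Identity (3) lets us recover all of $J$ from the range covered by (F4). We use the following form of the decomposition of the diagonal of the flag variety in $K$-theory (compare [KL, §1.6]). The proof is by the classical Bezoutian construction.

**Lemma 5.** For each $\sigma\in P$ there are finitely many $m_l\in\mathbb Z$ and $\beta_l,\gamma_l\in P$ such that
$$\chi(\sigma)=\sum_l m_l\,\chi(\lambda+\beta_l)\,\chi(\lambda+\gamma_l)^*\qquad\text{for all }\lambda\in P.$$

*Proof.* Put $x_j=e^{\varpi_j}$. In $\mathbb Z[P]\otimes\mathbb Z[P]$ write
$$\chi(\varpi_i)\otimes1-1\otimes\chi(\varpi_i)=\sum_jc_{ij}\,(x_j\otimes1-1\otimes x_j).$$
Let $\Omega=\det(c_{ij})=\sum m_{\beta\gamma}e^\beta\otimes e^\gamma$. Let $\pi_{w,w'}$ be the ring map $e^\beta\otimes e^\gamma\mapsto e^{w\beta+w'\gamma}$.

For $w\ne w'$, the matrix $\pi_{w,w'}(c_{ij})$ kills the nonzero vector $(wx_j-w'x_j)_j$. So $\pi_{w,w'}(\Omega)=0$. Also
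$$e^\rho\pi_{1,1}(\Omega)=\det\big(x_j\,\partial\chi(\varpi_i)/\partial x_j\big).$$
This is anti-invariant with highest term $e^\rho$, so it equals $A_\rho$. Consequently
$$\sum m_{\beta\gamma}A_{\lambda+\sigma+2\rho+\beta}\,A_{-\lambda+\gamma}=\sum_ww\big(e^{\sigma+\rho}A_\rho\big)=A_{\sigma+\rho}A_\rho .$$
Divide by $A_\rho^2$ and use $A_{-\lambda+\gamma}/A_\rho=\operatorname{sgn}(w_0)\chi(\lambda-\gamma-\rho)^*$. ∎

We repeatedly use Brauer's formula $f\chi(\gamma)=\sum_\eta f_\eta\,\chi(\gamma+\eta)$ for $W$-invariant $f=\sum f_\eta e^\eta$. We also use
$$\chi(\gamma-n\alpha)=-\chi\big(\gamma-(h_\alpha(\gamma)-n)\alpha\big),\tag{4}$$
$$|\gamma+\rho-n\alpha|^2-|\gamma+\rho|^2=n\,(n-h_\alpha(\gamma))\,|\alpha|^2 .\tag{5}$$

**Proposition 6.** For dominant $\lambda$,
$$J(\lambda)=-\sum_{\alpha>0}\ \sum_{0<n<h_\alpha(\lambda)}\{n\}_\alpha\,\chi(\lambda-n\alpha).$$

*Proof.* Call the right side $J'(\lambda)=\sum J'_{\lambda\nu}\chi(\nu)$. By (5), $J'_{\lambda\nu}=0$ unless $|\nu+\rho|<|\lambda+\rho|$. The same holds for $J_{\lambda\nu}$. Also $J'_{\nu\lambda}=J'_{\nu^*\lambda^*}$.

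*Step 1: $J'$ satisfies (3).* For $f\in\mathbb Z[P]^W$ define the finite sum
$$T(f)=-\sum_{n\ge1}\Big\langle f,\ \sum_{\alpha\in\Phi}\{n\}_\alpha e^{n\alpha}\Big\rangle .$$
Then $T(f)=T(f^*)$, and Brauer's formula gives
$$T(f\chi(\nu)^*)=-\sum_{\alpha\in\Phi}\sum_{n\ge1}\{n\}_\alpha\langle f,\chi(\nu-n\alpha)\rangle .\tag{6}$$

Take $f=\chi(\lambda)$. A nonzero term has $|\nu+\rho-n\alpha|=|\lambda+\rho|$.

* If $|\lambda+\rho|<|\nu+\rho|$, then (5) forces $n<h_\alpha(\nu)$, and the sum is $J'_{\nu\lambda}$.
* If the norms are equal, (5) forces $n=h_\alpha(\nu)$. By (4) the sum is $\delta_{\lambda\nu}\sum_{\alpha>0}\{h_\alpha(\nu)\}_\alpha$.

By symmetry in $\lambda$ and $\nu$, in all cases
$$T(\chi(\lambda)\chi(\nu)^*)=J'_{\lambda\nu}+J'_{\nu\lambda}+\delta_{\lambda\nu}\sum_{\alpha>0}\{h_\alpha(\nu)\}_\alpha .\tag{7}$$
The case $\nu=0$ says that $T(f)=\langle J'f,1\rangle+\langle f,1\rangle\sum_{\alpha>0}\{h_\alpha(0)\}_\alpha$ for all $f$. Substituting this into the left side of (7) gives (3) for $J'$.

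Put $R=J-J'$ and $\psi(f)=\langle Rf,1\rangle$. We have shown
$$\psi(\chi(\lambda)\chi(\nu)^*)=R_{\lambda\nu}+R_{\nu^*\lambda^*}.\tag{8}$$

*Step 2: for fixed $\lambda_0,\beta\in P$ and $\lambda=t\rho+\lambda_0$ with $t\gg0$, we have $R_{\lambda,\lambda-\beta}=0$.*

The element $J_{\lambda,\lambda-\beta}$ is the coefficient of $e^{\lambda-\beta}$ in $J(\lambda)\prod_{\alpha>0}(1-e^{-\alpha})$. It involves only the $g_{\lambda-\gamma}(\lambda)$ with $0\le\gamma\le\beta$. By (F4), it equals $\{h_\alpha(\lambda)-n\}_\alpha-\{n\}_\alpha$ if $\beta=n\alpha$ with $\alpha>0$ and $n\ge1$. Otherwise it is $0$.

On the other hand, by (4),
$$J'(\lambda)=\sum_{\alpha>0}\ \sum_{0<n<h_\alpha(\lambda)/2}\big(\{h_\alpha(\lambda)-n\}_\alpha-\{n\}_\alpha\big)\chi(\lambda-n\alpha).$$
By (5), a term contributing to $\chi(\lambda-\beta)$ has
$$n(h_\alpha(\lambda)-n)|\alpha|^2=2(\lambda+\rho,\beta)-|\beta|^2=O(t).$$
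So $n$ is bounded independently of $t$. For large $t$ the weight $\lambda-n\alpha$ is then dominant, which forces $n\alpha=\beta$. This proves Step 2.

*Step 3.* Apply Lemma 5 with $\lambda=t\rho$ and $t\gg0$. By (8) and Step 2, $\psi(\chi(\sigma))=0$ for every $\sigma$. So $R_{\lambda\nu}+R_{\nu^*\lambda^*}=0$ for all $\lambda,\nu$. The first summand vanishes unless $|\nu+\rho|<|\lambda+\rho|$. The second vanishes unless the reverse inequality holds. Hence $R=0$. ∎

## 5. Proofs of the determinant formulas

**Lemma 7.** Write $d(\boldsymbol\lambda;\nu)$ as a product of integer powers of elements $\{n\}_\alpha$. Then $\det\kappa(\boldsymbol\lambda;\nu)$ is the same product with each $\{n\}_\alpha$ replaced by $[n]_\alpha$.

*Proof.* Let $\deg:\Gamma\to\mathbb Z$ be the degree of the numerator minus the degree of the denominator. The replacement multiplies $d$ by $q^{-\deg d/2}$. By (1), it suffices to show
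$$\deg d(\boldsymbol\lambda;\nu)=2\,c(\boldsymbol\lambda;\nu)\,(\operatorname{wt}\boldsymbol\lambda-\nu,\rho).\tag{9}$$

Rescale the form on $V(\lambda)_\eta$ by $q^{(|\eta|^2-|\lambda|^2)/2}$. For the rescaled form $E_i$ and $F_i$ are adjoint. So its values on the bar-invariant basis $B(\lambda)$ are invariant under $q\mapsto q^{-1}$. Since $g_\eta(\lambda)$ has value $1$ at $q=0$, it follows that
$$\deg g_\eta(\lambda)=(|\lambda|^2-|\eta|^2)\dim V(\lambda)_\eta .$$

Let $\mathcal L$ be the Laplacian $e^\eta\mapsto|\eta|^2e^\eta$. Since $\mathcal LA_\rho=|\rho|^2A_\rho$, the operator
$$\partial f=A_\rho^{-1}\mathcal L(A_\rho f)-\mathcal Lf-|\rho|^2f$$
is a derivation. The Weyl character formula gives
$$\deg J(\lambda)=|\lambda|^2\chi(\lambda)-\mathcal L\chi(\lambda)=\partial\chi(\lambda)-2(\lambda,\rho)\chi(\lambda).$$
Apply $\deg$ to Proposition 3. The terms involving $\partial$ cancel by the Leibniz rule, and (9) remains. ∎

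**Proof of Theorem A.** Put $f=\prod_j\chi(\lambda_j)$. By (7) and Proposition 6,
$$\langle Jf,\chi(\nu)\rangle=T(f\chi(\nu)^*)-\langle f,J(\nu)\rangle-\langle f,\chi(\nu)\rangle\sum_{\alpha>0}\{h_\alpha(\nu)\}_\alpha .$$
The last two terms cancel the terms of (6) with $\alpha>0$ and $n\le h_\alpha(\nu)$. Rewrite the terms with $\alpha>0$ and $n>h_\alpha(\nu)$ using (4), and keep those with $\alpha<0$. The result is
$$\langle Jf,\chi(\nu)\rangle=\sum_{\alpha>0}\sum_{n\ge1}\big(\{h_\alpha(\nu)+n\}_\alpha-\{n\}_\alpha\big)\,c(\boldsymbol\lambda;\nu+n\alpha).$$
Insert this and Proposition 6 into Proposition 3, and apply Lemma 7. ∎

**Proof of Theorem B.** Put $\nu=\lambda+\xi$. Both $\lambda+\rho$ and $\nu+\rho$ are strictly dominant. So for $w\ne1$,
$$|w(\nu+\rho)-(\lambda+\rho)|>|\xi|=|\mu| .$$
Hence, for every weight $\eta$ of $V(\mu)$,
$$\langle\chi(\lambda+\eta),\chi(\nu)\rangle=\delta_{\eta\xi}.\tag{10}$$
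By Brauer's formula, $c(\lambda,\mu;\nu)=1$ and $\langle\chi(\lambda)J(\mu),\chi(\nu)\rangle=g_\xi(\mu)=0$.

For every $\gamma\in P$ we have
$$J(\chi(\gamma))=-\sum_{\alpha\in\Phi}\ \sum_{0<n<h_\alpha(\gamma)}\{n\}_\alpha\chi(\gamma-n\alpha).$$
Indeed, both sides alternate under the dot action of $W$, and they agree for dominant $\gamma$. So by Proposition 3, $d(\lambda,\mu;\nu)$ is the coefficient of $\chi(\nu)$ in
$$\sum_{\eta}\sum_{\alpha\in\Phi}\sum_{n\ge1}\dim V(\mu)_\eta\,\big(\mathbf 1_{n<h_\alpha(\lambda)}-\mathbf 1_{n<h_\alpha(\lambda+\eta)}\big)\,\{n\}_\alpha\,\chi(\lambda+\eta-n\alpha).$$

Put $j=h_\alpha(\lambda+\eta)-n$. The bracket is $-1$ if $0<j\le(\eta,\alpha^\vee)$, is $+1$ if $(\eta,\alpha^\vee)<j\le0$, and is $0$ otherwise. By (4), the character equals $-\chi(\lambda+\eta-j\alpha)$.

When the bracket is nonzero, $\eta-j\alpha$ is a weight of $V(\mu)$ on the segment from $\eta$ to $s_\alpha\eta$. By (10), the term contributes only if this weight is $\xi$. Since $\xi$ has maximal length, it must be an endpoint of the segment. There are two cases:

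* $\eta=s_\alpha\xi$ and $n=h_\alpha(\lambda)$, contributing $\{h_\alpha(\lambda)\}_\alpha$;
* $\eta=\xi$ and $n=h_\alpha(\nu)$, contributing $-\{h_\alpha(\nu)\}_\alpha$.

Each case occurs exactly when $(\xi,\alpha)<0$ and $\alpha>0$, the latter because $n\ge1$. Now apply Lemma 7. ∎

**Proof of Corollary C.** The trihedron pairing of [BW] is the evaluation of invariant functionals on invariant vectors of $V(\boldsymbol\lambda)$. The basis of vectors is $\{b^*:b\in B(\boldsymbol\lambda)^0\}$. The basis of functionals is transported from the dual canonical invariants of $V(\lambda_3^*,\lambda_2^*,\lambda_1^*)$.

The transport uses the isomorphisms $\nabla(\lambda_j^*)\cong\Delta(\lambda_j)^*$, which are unique up to units of $\mathcal A$. By Lemma 1, the transported basis is an $\mathcal A$-basis of $\operatorname{Hom}(\Delta(\boldsymbol\lambda),\mathcal A)$, and so is $\{f_b\}$. Since $f_b(b'^*)=(b^*,b'^*)$, the trihedron determinant is a unit times $\det\kappa(\boldsymbol\lambda;0)$. Apply Theorem A, noting that $[n]_{q^e}=[ne]/[e]$. ∎

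## 6. Double ladder bases

We now extend scalars to $\Bbbk_0$. For a word $w=a_1\cdots a_k$ in the Dynkin nodes, put $M_w=\Delta(\varpi_{a_1},\dots,\varpi_{a_k})$ and $\operatorname{wt}w=\sum\varpi_{a_j}$. We write $v$ for the top vector of any $M_w$. The form on $M_w$ is perfect, because $\Pi$ is invertible.

The objects of $\mathbf{Fund}_\Bbbk$ are words. Its morphisms are the weight-preserving maps $\Bbbk\otimes M_w\to\Bbbk\otimes M_y$ that commute with all divided powers. The $R$-matrix makes it braided [Lu, 24.1 and Ch. 32].

Call a morphism between words of equal weight *neutral* if it sends $v$ to a unit multiple of $v$. Braids and their adjoints are neutral. Fix a word $x_\lambda$ of weight $\lambda$ for each dominant $\lambda$. Let $p:M_{x_\lambda}\to\nabla(\lambda)$ be the adjoint of the inclusion $\Delta(\lambda)\subset M_{x_\lambda}$.

**Lemma 8.** For each $b\in B(\varpi_a)$ there is a morphism $Y_b:x_{\varepsilon(b)}a\to x_{\varphi(b)}$ over $\Bbbk_0$ such that $Y_b(v\otimes b')=\delta_{bb'}v$ whenever $\operatorname{wt}b'=\operatorname{wt}b$.

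*Proof.* First, every extension $0\to\nabla(\tau)\to X\to\Delta(\sigma)\to0$ of weight modules splits. If $\tau\not>\sigma$, a lift of $v_\sigma$ of weight $\sigma$ is singular. Since $X$ is a lattice in a finite-dimensional module, this lift generates a copy of $\Delta(\sigma)$. If $\tau>\sigma$, dualize.

By (F3), the map $f_{v\otimes b}:M_{x_{\varepsilon(b)}a}\to\nabla(\varphi(b))$ has the required values. By (F2), its source has a filtration by Weyl modules. By the dual of (F2), $p$ is onto and its kernel has a filtration by dual Weyl modules. So $f_{v\otimes b}$ lifts through $p$, and the lift is $Y_b$. ∎

Fix these maps. For the highest $b$, $Y_b$ is the identity of $a$.

A *path* for $w$ is a sequence $\mathbf p=(b_1,\dots,b_k)$ with $b_j\in B(\varpi_{a_j})$, such that $\sum_{i<j}\operatorname{wt}b_i-\varepsilon(b_j)$ is dominant for every $j$. Let $\mathcal P(w,\lambda)$ be the set of paths of total weight $\lambda$. By (F3), its size is the multiplicity of $V(\lambda)$ in the tensor product.

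Define the *light ladder* $LL_{\mathbf p}:w\to x_\lambda$ recursively. For the empty path it is the identity. If $\mathbf p$ has weight $\sigma$, put
$$LL_{\mathbf pb}=N'\circ(1\otimes Y_b)\circ\big((N\circ LL_{\mathbf p})\otimes1_a\big).\tag{11}$$
Here $N:x_\sigma\to x_{\sigma-\varepsilon(b)}x_{\varepsilon(b)}$ and $N':x_{\sigma-\varepsilon(b)}x_{\varphi(b)}\to x_{\sigma+\operatorname{wt}b}$ are fixed braids.

Let $LL_{\mathbf p}^\flat$ be the upside-down diagram. It is obtained by reversing the order of composition, inverting the braids, and replacing $Y_b$ by $Y_b^\flat=\mathbb D(Y_b)$. The *double ladders* from $w$ to $y$ are the maps
$$LL_{\mathbf r}^\flat\circ LL_{\mathbf p},\qquad \mathbf p\in\mathcal P(w,\lambda),\quad \mathbf r\in\mathcal P(y,\lambda).$$

**Lemma 9.** The maps $p\circ LL_{\mathbf p}$, for $\mathbf p\in\mathcal P(w,\lambda)$, form a $\Bbbk_0$-basis of $\operatorname{Hom}(M_w,\nabla(\lambda))$. This remains true if the braids in (11) are replaced by arbitrary neutral maps.

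*Proof.* The number of maps equals the rank, so it suffices to prove that they span. Induct on the length of the word.

Let $g:M_w\otimes M_a\to\nabla(\lambda)$ be nonzero. In the filtration (F2) of $M_w$, let $j$ be minimal with $g(M^j\otimes M_a)\ne0$, and put $\sigma=\nu_j$.

The maps $LL_{\mathbf p}$ with $\mathbf p\in\mathcal P(w,\sigma)$ kill $M^{j-1}$, since all weights of their target are $\le\sigma$. By induction and Lemma 1, they induce a basis of $\operatorname{Hom}(M^j/M^{j-1},\Delta(\sigma))$.

By (2), the restriction of $pN'(1\otimes Y_b)(N\otimes1)$ to $\Delta(\sigma)\otimes M_a$ is a unit multiple of $L_{\sigma,b}$. The $L_{\sigma,b}$ with $\operatorname{wt}b=\lambda-\sigma$ form a basis of $\operatorname{Hom}(\Delta(\sigma)\otimes M_a,\nabla(\lambda))$.

So we can subtract from $g$ a combination of the maps $p\circ LL_{\mathbf pb}$ to make it vanish on $M^j\otimes M_a$. Repeat until $g=0$. ∎

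**Proof of Theorem D(1).** List the weights of $M_w$ so that larger weights come first. Suppose a morphism $f:w\to y$ over $\Bbbk$ vanishes on all weights listed before $\lambda$. Consider the bilinear form $(f(m),m')$ on the weight $\lambda$ spaces. It determines $f$ on that weight space.

This form vanishes if $m$ is in the image of some $F_i^{(n)}$. By contravariance, it also vanishes if $m'$ is. So it is a bilinear form on $(\Bbbk\otimes C_\lambda(w))\times(\Bbbk\otimes C_\lambda(y))$. In particular it is zero unless $\lambda$ is dominant.

A double ladder through $x_\lambda$ vanishes on all weights listed before $\lambda$. Its bilinear form is
$$(v,LL_{\mathbf p}\,m)\cdot\big(v,(LL_{\mathbf r}^\flat)^\dagger m'\big).$$
Up to a unit, $(LL_{\mathbf r}^\flat)^\dagger$ is a light ladder built with other neutral maps. By Lemmas 1 and 9, these forms are a basis of all bilinear forms on that product. Spanning and linear independence follow by induction along the list of weights. ∎

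## 7. A finite presentation

Let $\mathcal F$ be the free $\Bbbk$-linear strict braided monoidal category on the Dynkin nodes and on symbols $Y_b,Y_b^\flat$ for non-highest $b$. For highest $b$ we keep the convention $Y_b=\mathrm{id}$. The operation $\flat$ is an anti-automorphism of $\mathcal F$, and there is an evaluation functor $\mathcal F\to\mathbf{Fund}_\Bbbk$.

For non-highest $b$, call $1\otimes Y_b\otimes1$ a *down layer* and $1\otimes Y_b^\flat\otimes1$ an *up layer*. A *diagram* is a composite of layers and braids. A *down diagram* has no up layers. The *height* of a word $w$ is $(\operatorname{wt}w,2\rho)\in\mathbb Z_{\ge0}$. Braids preserve height, down layers strictly lower it, and up layers strictly raise it.

Let $m$ be the greatest length of a source or target of any $Y_b$. Call a diagram *small* if it has the form $C'\circ\beta\circ C$, where:

* each of $C$ and $C'$ is a layer or an identity;
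* $\beta$ is a braid on at most $2m$ strands in which no two strands cross twice.

There are finitely many small diagrams. By Theorem D(1), the value of each has a unique expansion in double ladders, with coefficients in $\Bbbk_0$.

**Definition.** $\mathbf{Web}_\Bbbk$ is the quotient of $\mathcal F$ by the relations equating each small diagram with its double ladder expansion.

Theorem D(2) says that $\mathbf{Web}_\Bbbk\to\mathbf{Fund}_\Bbbk$ is an isomorphism. By part (1), it suffices to show that double ladders span $\mathbf{Web}_\Bbbk$. We work in $\mathbf{Web}_\Bbbk$ from now on. Call a morphism to $x$ *lower* if it is a combination of morphisms that factor through words of smaller height than $x$.

**Lemma 10.**

(a) Let $\beta$ be a braid word with $n$ crossings. Let $\beta'$ be a braid with the same permutation in which no two strands cross twice. Then $\beta$ is a unit multiple of $\beta'$ plus a combination of terms
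$$\beta_1\circ C\circ\gamma\circ D\circ\beta_2 .$$
Here $D$ is a down layer, $C$ is an up layer, $\gamma$ is a braid, and $\beta_1,\beta_2$ are braids with fewer than $n$ crossings.

(b) Any two braids with the same source and target agree up to a unit, modulo lower morphisms.

*Proof.* Among the double ladders $aa'\to a'a$, one is a braid $\beta_0$. All the others have the form $Y_{b'}^\flat\gamma Y_b$ with $\gamma$ a braid.

The positive crossing, the negative crossing and, when $a=a'$, the identity are small. In their expansions $\beta_0$ has a unit coefficient, as one sees by evaluating on $v$. Eliminating $\beta_0$, these morphisms agree up to units modulo terms $Y_{b'}^\flat\gamma Y_b$. So changing one crossing costs a unit and error terms as in (a).

Make all crossings of $\beta$ positive. If the word is not reduced, braid moves produce the square of a generator. Change one of those two crossings and cancel them. Repeat until the word is reduced. Any two reduced words for a permutation are related by braid moves, so further crossing changes lead to $\beta'$. This proves (a).

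For (b), by (a) only the permutation matters. The permutations fixing a word are generated by conjugates of transpositions of adjacent equal letters. A crossing of equal letters is a unit multiple of the identity modulo lower morphisms, as shown above. ∎

**Lemma 11.** Consider $D\circ\beta\circ C$, where $D$ is a down layer, $\beta$ is a braid, and $C$ is either an up layer or a map $1\otimes Y_c$ with $c$ arbitrary. There is a braid $\beta'$ with the same permutation as $\beta$, in which no two strands cross twice, such that
$$D\circ\beta'\circ C=\gamma_1\circ(1\otimes X)\circ\gamma_2$$
with $\gamma_1,\gamma_2$ braids and $X$ small. If $C=1\otimes Y_c$, then $\gamma_2$ does not involve the last strand, and that strand is an input of $X$.

*Proof.* Call a strand of $\beta$ *active* if it leaves the vertex of $C$ or enters the vertex of $D$. When $c$ is highest, count the last strand as leaving the vertex. At most $2m$ strands are active. Take a reduced word for the permutation, and choose its crossings so that inactive strands pass over active ones. This defines $\beta'$.

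At each level of $D\beta'C$, consider the braid that moves the inactive strands to the left over all the others, preserving the order within both groups. Conjugate each crossing and layer by these braids. A crossing between the two groups becomes the identity. By naturality of the braiding, every other crossing or layer becomes a morphism of one group alone.

So the diagram equals $s_1^{-1}(\theta\otimes X)s_0$, where $s_0,s_1,\theta$ are braids and $X$ is small. If $C=1\otimes Y_c$, no inactive strand lies to the right of the inputs of $Y_c$. Hence $s_0$ does not involve the last strand. ∎

**Proof of Theorem D(2).**

*Step 1: every morphism is a combination of down diagrams and a lower morphism.*

Call $D\beta C$ a *peak* of height $t$ if $C$ is an up layer, $D$ is a down layer, and $\beta$ is a braid on a word of height $t$. We claim that such a peak is a combination of diagrams passing only through heights $<t$.

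Induct on the number of crossings of $\beta$, and apply Lemma 10(a) with $\beta'$ from Lemma 11. Each error term consists of two peaks with fewer crossings, joined by a braid at height $<t$. In the main term, expand $X$ in double ladders. A double ladder never rises above the larger of the heights of its source and target. This proves the claim.

Removing a highest peak in this way creates only peaks of smaller height. Induct on the greatest height of a peak, and then on the number of peaks of that height. We find that every diagram is a combination of diagrams without peaks. In such a diagram all down layers precede all up layers. If it contains an up layer, it is lower.

*Step 2: isolating the last strand.*

Call $(1\otimes Y_c)\circ(Z\otimes1_a)$ a *tier* if $Z$ is a down diagram and $c\in B(\varpi_a)$. We claim that, modulo lower morphisms, $\operatorname{Hom}(wa,x)$ is spanned by tiers followed by braids.

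The identity of $wa$ is a tier. So it suffices to treat $f\circ T$, where $T:wa\to z$ is a tier and $f:z\to x$ is arbitrary. Induct on the height of $z$. By Step 1 we may assume that $f$ is a down diagram. If $f$ is a braid we are done. Otherwise $f=f'\circ D\circ\beta$, with $D$ a down layer and $\beta$ a braid.

A tier precomposed with $Z\otimes1_a$ is again a tier. So it is enough to prove the following statement:

> $D\circ\beta\circ(1\otimes Y_c)$ is a combination of morphisms $g\circ T'$, where $T'$ is a tier whose target has smaller height than $z$.

Induct on the number of crossings of $\beta$, and apply Lemmas 10(a) and 11. Each error term begins with $D'\circ\beta_2\circ(1\otimes Y_c)$, where $D'$ is a down layer and $\beta_2$ has fewer crossings. These terms are covered by induction.

In the main term $\gamma_1(1\otimes X)\gamma_2$, expand $X$ in double ladders. By (11) and the last assertion of Lemma 11, each resulting term begins with a tier. That tier is followed only by braids and up layers. So the height of its target is at most that of the target of $D$, which is smaller than the height of $z$.

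*Step 3: light ladders span modulo lower morphisms.*

Let $\operatorname{wt}x=\lambda$ and fix any braid $\beta_x:x_\lambda\to x$. We claim that, modulo lower morphisms, $\operatorname{Hom}(w,x)$ is spanned by the maps $\beta_x\circ LL_{\mathbf p}$ with $\mathbf p\in\mathcal P(w,\lambda)$.

Induct on the length of the source. For the empty word this follows from Step 1. For the word $wa$, it suffices to treat $f\circ(Z\otimes1_a)$ for arbitrary $Z:w\to u$ and $f:ua\to x$. We do so by a second induction, on the height of $u$.

Apply Step 2 to $f$ and absorb the down diagram into $Z$. This does not increase the height of $u$, and it lets us assume $f=\beta\circ(1\otimes Y_c)$ with $\beta$ a braid. Put $\sigma=\operatorname{wt}u$. Braids on the strands to the left of $Y_c$ commute with $Y_c$. So we may also assume $u=x_{\sigma-\varepsilon(c)}x_{\varepsilon(c)}$.

By the first induction, $Z$ is a combination of maps $N\circ LL_{\mathbf p}$, with $N$ as in (11), and a lower morphism. The lower morphism is covered by the second induction. Each remaining term is
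$$\beta\circ(1\otimes Y_c)\circ\big((N\circ LL_{\mathbf p})\otimes1_a\big).$$
By Lemma 10(b), this is a unit multiple of $\beta_x\circ LL_{\mathbf pc}$ modulo lower morphisms.

*Step 4: conclusion.*

Steps 1–3 used only that small diagrams are combinations of double ladders, with the unit coefficients noted in Lemma 10. Small diagrams and double ladders are both stable under $\flat$. So the upside-down version of Step 3 also holds.

Now take morphisms $f:w\to x$ and $g:x\to y$. Apply Step 3 to $f$ and its upside-down version to $g$. Then $g\circ f$ is a combination of double ladders
$$LL_{\mathbf r}^\flat\,\beta_x^{-1}\beta_x\,LL_{\mathbf p}=LL_{\mathbf r}^\flat\,LL_{\mathbf p}$$
and of morphisms factoring through words of smaller height than $x$. By induction on that height, double ladders span. ∎
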